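# Monotonicity in arbitrary epigraphs bounded from below, and in half-spaces when $f(0)<0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that positive Dirichlet solutions of $-\Delta u=f(u)$, with $f$ Lipschitz and $f(0)\ge0$, are strictly increasing in every epigraph bounded from below. No regularity of the boundary is needed. The solution may have Täcklind growth, for instance $e^{C|x|^2}$, and this condition is optimal for $N\ge3$. In a half-space we remove the hypothesis $f(0)\ge0$ in every dimension. For $N\ge9$ we show that it cannot be removed even in almost flat analytic epigraphs.

## 1. Introduction

Let $N\ge2$, $n=N-1$ and $x=(y,t)\in\mathbb R^n\times\mathbb R$. We study solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ of

$$-\Delta u=f(u),\quad u>0\quad\text{in }\Omega=\{t>g(y)\},\qquad u=0\quad\text{on }\partial\Omega. \tag{1}$$

Here $g$ is bounded from below, and we normalize $g\ge0$. We extend $u$ by zero to $\mathbb R^N$. A *finite strip* is a set $\{0<t<R\}$. Our standing hypothesis is:

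**(L)** Either $f$ is globally Lipschitz on $[0,\infty)$, or $f$ is locally Lipschitz on $[0,\infty)$ and $u$ is bounded on finite strips.

### Known results

*Epigraphs.* For general $f$ with $f(0)\ge0$, the best results I know are those of Beuvin, Farina and Sciunzi [BFS, Theorems 1.1–1.3 and §5]. They prove $u_t>0$ under (L) and three further assumptions:

1. $g$ is uniformly continuous or, more generally, its translates have a compactness property (their class $\mathcal G$).
2. $\Omega$ satisfies a uniform exterior cone condition. Alternatively, $u$ is uniformly continuous on finite strips and $\liminf_{s\to0^+}f(s)/s>0$.
3. $u$ grows at most exponentially on finite strips.

Other results concern coercive epigraphs [EL, BFS], special nonlinearities [BCN2, BFS, J], or overdetermined problems [BF].

*Half-spaces.* For $f(0)\ge0$, monotonicity under (L) is due to Berestycki, Caffarelli and Nirenberg [BCN1] and Farina [F]. See [SV] for a weakening of the boundedness assumption. The case $f(0)<0$ is settled for $N=2$ [BCN1, FS], and [BCN1] left it open for $N\ge3$. There I know only partial results, by Farina and Soave [FSo] and by Cortázar, Elgueta and García-Melián [CEG]. The latter obtain the alternative of Theorem 2 below under additional hypotheses, and settle the case $f(u)=u-1$.

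### New results

A function has *Täcklind growth* if it is bounded by $Ce^{|x|h(|x|)}$, where $h:[0,\infty)\to[1,\infty)$ is nondecreasing and $\int_0^\infty dr/h(r)=\infty$. Examples are bounded functions, $e^{C|x|^2}$ and $e^{C|x|^2\log(2+|x|)}$.

**Theorem 1.** *Let $\Omega\subset\{t>0\}$ be any nonempty open set with $\Omega+se_N\subset\Omega$ for all $s>0$. Equivalently, $g:\mathbb R^n\to[0,\infty]$ is upper semicontinuous and not identically $\infty$. Let $u$ solve (1) and have Täcklind growth on each finite strip. Assume (L) and $f(0)\ge0$. Then $u_t>0$ in $\Omega$.*

Thus assumptions 1 and 2 are removed and assumption 3 is weakened. A solution that is uniformly continuous on finite strips is bounded on them, so Theorem 1 contains Theorems 1.1–1.3 of [BFS] and their extensions to $\mathcal G$.

The nonexistence theorems of [BFS, §6] use the class $\mathcal G$ and the cone condition only to obtain monotonicity. They therefore hold in every continuous epigraph bounded from below.

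**Theorem 2.** *Let $N\ge2$, and let $u\in C^2(\mathbb R^N_+)\cap C(\overline{\mathbb R^N_+})$ be a nonnegative solution of $-\Delta u=f(u)$ in $\mathbb R^N_+=\{t>0\}$ with $u(y,0)=0$. Assume (L) and $f(0)<0$. Then either $u_t>0$ in $\mathbb R^N_+$, or $u=u_0(t)$ and $u_0$ is periodic, where*

$$-u_0''=f(u_0),\qquad u_0(0)=u_0'(0)=0 .$$

*In particular, every positive solution satisfying (L) is strictly increasing in $t$.*

No growth assumption is made in Theorem 2 when $f$ is globally Lipschitz. In epigraphs, by contrast, both the growth condition and the sign condition are needed.

**Theorem 3.**

*(a) Let $N\ge3$, and let $h:[0,\infty)\to[1,\infty)$ be nondecreasing with $\int_0^\infty dr/h<\infty$. There are a locally Lipschitz $g\ge0$ and a solution of (1) with $f=0$ such that $u\le Ce^{|x|h(|x|)}$ and $u(y,t)\to0$ as $t\to\infty$ for every $y$.*

*(b) Let $N\ge9$, $f(u)=u-1$ and $\eta>0$. There are a real-analytic $g>0$ with $g+|\nabla g|<\eta$ and a bounded solution of (1) that is not monotone in $t$.*

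I do not know whether (a) holds for $N=2$, or (b) for $N\le8$.

### Methods

Both positive results use moving planes. For Theorem 1 we take no limits of translated domains. We compare two functions of $y$ alone: a vertical average of the failure of the reflection inequality, and a vertical geometric mean of two supersolutions. For Theorem 2 we linearize at carefully selected points and prove a Liouville theorem for the linearized equation.

Several ingredients are borrowed.

- The logarithmic substitution for supersolutions is classical (Picone, Moser).
- Projection of a positive part onto a sine in a strip is also used in [LS].
- Lemma 4 is a form of Täcklind's theorem [T], proved by a standard iteration (compare [G]).
- The proof of (9) is a known route to Carleson's estimate (compare [DS]).
- Theorem 3(a) was suggested by harmonic functions in thin horns [IP]. Theorem 3(b) uses the classical separation of variables in parabolic coordinates.

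### Notation

Put $u^\mu(y,t)=u(y,2\mu-t)$ and

$$\lambda=\sup\{\Lambda:\ u\le u^\mu\text{ in }\{t\le\mu\}\text{ for all }\mu\le\Lambda\}.$$

Since $u=0$ for $t\le0$, we have $\lambda\ge0$. If $\lambda<\infty$, then $u\le u^\lambda$ in $\{t\le\lambda\}$ by continuity.

We use the following form of Kato's inequality.

**(K)** Let $z\ge0$ be continuous and $F$ locally bounded. If $z$ is $C^2$ with $\Delta z\ge F$ in $\{z>0\}$, then $\Delta z\ge F\mathbf 1_{\{z>0\}}$ in distributions.

To see this, compute $\Delta\beta_j(z)$ for smooth convex functions $\beta_j$ that vanish near $0$ and satisfy $\beta_j'\uparrow1$ on $(0,\infty)$.

## 2. Proof of Theorem 1

**Lemma 4.** *Let $Z\ge0$ be continuous on $\mathbb R^d\times[0,T]$, with Täcklind growth uniformly in $\tau\in[0,T]$, and $Z(\cdot,0)=0$. Suppose that $Z_\tau-\Delta Z\le LZ$ in distributions in the open set $\{Z>0,\ 0<\tau<T\}$, where $L\ge0$. Then $Z\equiv0$.*

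*Proof.* Multiplying by $e^{-L\tau}/C$, we may assume $L=0$ and $Z\le e^{|x|h(|x|)}$. Put

$$S(R,\tau)=\max_{|x|_\infty\le R}Z(x,\tau),\qquad H=H(R)=2\sqrt d\,h(2\sqrt d R),\qquad a=3H.$$

Then $S(2R,\tau)\le e^{RH}$. For $|x|_\infty\le2R$ and $\tau\ge\tau_0$, the weak maximum principle gives

$$Z(x,\tau)\le S(2R,\tau_0)+e^{RH-2aR+a^2(\tau-\tau_0)}\sum_{i=1}^d2\cosh(ax_i).$$

The right side is positive and caloric, so the differential inequality is needed only where $Z>0$. It follows that

$$S(R,\tau)\le S(2R,\tau_0)+2de^{-R}\qquad\text{if }0\le\tau-\tau_0\le R/(9H(R)).$$

The condition on $h$ gives $\sum_j2^jR/H(2^jR)=\infty$. Iterating, we therefore reach time $0$ in finitely many steps, and $S(R,\tau)\le2d\sum_{j\ge0}e^{-2^jR}$. Let $R\to\infty$. ∎

Suppose for contradiction that $\lambda<\infty$. The case $\lambda=0$ is allowed. Let $L$ be a Lipschitz constant of $f$ on the range of $u$ in $\{t\le3\lambda+3\}$. Then $f(u)\ge-Lu$ there.

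Fix the following, in this order:

- $k=(2L+2\pi^2+1)^{1/2}$ and $\delta=\pi/(6k)<1/8$.
- $\chi$, the positive first Dirichlet eigenfunction of $(-2,\lambda-\delta)$, extended by zero, with $\int\chi^2=1$. The interval has length at least $1$, so $\int\chi'^2\le\pi^2$.
- $J=[-1,\lambda-2\delta]$, $c_0=\min_J\chi>0$ and $K=4k^2/c_0^2$.

Let $\varepsilon\in(0,\delta)$ be any number so small that

$$\varepsilon+\sqrt{2\varepsilon K}<\exp\big(-2\sqrt{(\lambda+1)K}\big). \tag{2}$$

Put

$$\mu=\lambda+\varepsilon,\qquad \omega=\{y:g(y)<\mu\},\qquad \phi=(u-u^\mu)^+\mathbf 1_{\{t\le\mu\}} .$$

We shall prove $\phi\equiv0$. This contradicts the definition of $\lambda$.

The set $\omega$ is open. The function $\phi$ is continuous, satisfies $\phi\le u$, and vanishes outside $\omega\times(0,\mu)$. Where $\phi>0$, both the point and its reflection lie in $\Omega$. Hence (K) gives

$$\Delta\phi\ge-L\phi\quad\text{in }\mathcal D'(\mathbb R^N). \tag{3}$$

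Define an open set $B\subset\omega$ and a bounded potential $V$ by

$$B=\{y:\ \phi(y,t)>0\text{ for some }t\le\lambda-2\delta\},\qquad V=k^2\mathbf 1_{\mathbb R^n\setminus B}-L .$$

### Step 1. A subsolution in the horizontal variables

Let

$$\zeta(t)=\sin\big(k\min\{(\mu-t)^+,3\delta\}\big),\qquad \Phi(y)=\int\phi(y,t)\zeta(t)\,dt .$$

The function $\Phi$ is continuous, has Täcklind growth, and vanishes outside $\omega$.

Since $3k\delta=\pi/2$, the distribution $\zeta''$ equals $-k^2\zeta\mathbf 1_{(\mu-3\delta,\mu)}$ plus a point mass at $t=\mu$, where $\phi$ vanishes. Integrating (3) against mollifications of $\zeta$ and passing to the limit, we get

$$\Delta\Phi\ge-L\Phi+k^2\int_{\mu-3\delta}^\mu\phi\zeta\,dt .$$

The last integral is nonnegative. It equals $\Phi(y)$ when $y\notin B$, because $\mu-3\delta<\lambda-2\delta$. Thus

$$\Delta\Phi\ge V\Phi\quad\text{in }\mathcal D'(\mathbb R^n). \tag{4}$$

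### Step 2. A strict supersolution

On the cylinder $\omega\times(-3,\lambda-\varepsilon)$ define

$$v_1=u^\lambda,\qquad v_2=(1+\varepsilon)u^\lambda-u .$$

This cylinder crosses $\partial\Omega$, but its reflection in $\{t=\lambda\}$ lies in $\Omega$. Hence $v_2\ge\varepsilon v_1>0$ and $\Delta v_1\le Lv_1$.

By (K) and $f(0)\ge0$, we have $-\Delta u\le f(u)$ in $\mathcal D'(\mathbb R^N)$. So in the cylinder

$$\Delta(u^\lambda-u)\le f(u)-f(u^\lambda)\le L(u^\lambda-u),$$

and therefore $\Delta v_2\le Lv_2$ in distributions.

Put $\ell_i=\log v_i$. For $y\in\omega$ define

$$W(y)=\exp\Big(\frac12\sum_{i=1}^2\int\chi^2\ell_i\,dt\Big),\qquad E(y)=\max_{i=1,2}\ \sup_{s\ne t\in J}\frac{|\ell_i(y,s)-\ell_i(y,t)|^2}{|s-t|}.$$

We claim that

$$\Delta W\le\Big(L+2\pi^2-\frac{c_0^2}4\min\{E,K\}\Big)W\quad\text{in }\mathcal D'(\omega). \tag{5}$$

Suppose first that the $v_i$ are smooth. Then

$$\Delta_y\ell_i+|\nabla_y\ell_i|^2\le L-\partial_t^2\ell_i-(\partial_t\ell_i)^2,$$

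and

$$-\int\chi^2\partial_t^2\ell_i=2\int\chi\chi'\partial_t\ell_i\le2\pi^2+\frac12\int\chi^2(\partial_t\ell_i)^2 .$$

Applying Jensen's inequality to $|\nabla\log W|^2$, we obtain

$$\frac{\Delta W}W\le\frac12\sum_i\int\chi^2\big(\Delta_y\ell_i+|\nabla_y\ell_i|^2\big)\le L+2\pi^2-\frac14\sum_i\int\chi^2(\partial_t\ell_i)^2 .$$

By Cauchy–Schwarz the last sum is at least $c_0^2E$. This proves (5) for smooth $v_i$.

In general, mollify the $v_i$. Positivity and the inequalities $\Delta v_i\le Lv_i$ are preserved on compact subsets of the cylinder. The corresponding functions satisfy $W_j\to W$ locally uniformly and $\liminf E_j\ge E$ pointwise. Fatou's lemma gives (5).

Next we show that $E>K$ on $B$. Let $y\in B$, and choose $t\in(0,\lambda-2\delta]$ with

$$u(y,t)>u^\mu(y,t)=v_1(y,t-2\varepsilon).$$

Both $t$ and $t-2\varepsilon$ lie in $J$. Suppose $E(y)\le K$. Using $1-e^{-s}\le s$, we find

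$$\frac{v_2(y,t)}{v_1(y,t)}<\varepsilon+1-\frac{v_1(y,t-2\varepsilon)}{v_1(y,t)}\le\varepsilon+\sqrt{2\varepsilon K}.$$

On the other hand, $v_2/v_1=1+\varepsilon$ at $(y,-1)$. So $E(y)\le K$ also gives

$$\frac{v_2(y,t)}{v_1(y,t)}\ge\exp\big(-2\sqrt{(\lambda+1)K}\big).$$

These two bounds contradict (2).

Hence the coefficient in (5) is at most $L+2\pi^2-k^2\mathbf 1_B=V-1$, and

$$\Delta W\le(V-1)W\quad\text{in }\mathcal D'(\omega). \tag{6}$$

### Step 3. The ratio $\Phi/W$ is bounded

Fix $s\in[0,2\lambda+2]$. For $0\le\tau\le1$ consider the Galilean transform

$$U(y,t,\tau)=u(y,t+s\tau)\exp\Big(\frac{st}2+\Big(\frac{s^2}4+2L\Big)\tau\Big).$$

If $\phi(y,t)>0$, then $(y,t+s\tau)\in\Omega\cap\{t\le3\lambda+3\}$. At such points

$$U_\tau-\Delta U=\Big(2L+\frac{f(u)}u(y,t+s\tau)\Big)U\ge LU .$$

Also $U(\cdot,0)\ge u\ge\phi$. By (3), Lemma 4 applies to $(\phi-U)^+$, so $\phi\le U$. Taking $\tau=1$ gives

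$$\phi(y,t)\le C\,u(y,t+s)\qquad\text{for }0\le s\le2\lambda+2, \tag{7}$$

with $C=C(\lambda,L)$.

Since $v_2\ge\varepsilon v_1$, we have

$$W(y)\ge\sqrt\varepsilon\,\min\{u(y,t'):\lambda+\delta\le t'\le2\lambda+2\}.$$

As $\lambda+\delta>\mu$, estimate (7) yields a constant $A$ such that

$$\Phi\le AW\quad\text{in }\omega. \tag{8}$$

### Step 4. Conclusion

Let $Z(y,\tau)=(\Phi(y)-Ae^{-\tau}W(y))^+$ for $y\in\omega$, and $Z=0$ otherwise. Since $0\le Z\le\Phi$, the function $Z$ is continuous and has Täcklind growth. By (8), $Z(\cdot,0)=0$. In $\{Z>0\}$, (4) and (6) give

$$Z_\tau-\Delta Z\le-VZ\le LZ .$$

By Lemma 4, $\Phi\le Ae^{-\tau}W$ in $\omega$ for all $\tau>0$. Hence $\Phi\equiv0$, and so $\phi\equiv0$. This contradiction proves $\lambda=\infty$.

Finally, let $(y,\mu)$ be any point of $\Omega$. In $\Omega\cap\{t<\mu\}$ the function $u^\mu-u\ge0$ solves a linear equation with bounded coefficient. It is positive at $(y,g(y))$. By continuity and the strong maximum principle, it is positive on the component containing $\{y\}\times(g(y),\mu)$. Hopf's lemma at $(y,\mu)$ gives $u_t(y,\mu)>0$. ∎

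## 3. Proof of Theorem 2

### Step 1. Preliminary estimates

Put $b(y)=1+u(y,1)$ and $Q_R(y)=\{(y',t):|y'-y|\le R,\ 0\le t\le R\}$. We claim that

$$\|u\|_{C^{1,1/2}(Q_R(y))}\le C_R\,b(y),\qquad b(y)\le Ce^{\beta|y|}, \tag{9}$$

with constants independent of $y$.

On finite strips, $|\Delta(1+u)|\le C(1+u)$. Harnack chains give the second estimate, and also $1+u\le C_Rt^{-\gamma}b(y)$ in $Q_R(y)$ for some $\gamma>0$.

By (K) and $f(0)<0$, the zero extension satisfies $\Delta u\ge-Lu$ below any fixed height. The local maximum principle $\sup_{B_1}u\le C_p\|u\|_{L^p(B_2)}$ holds for every $p>0$ ([GT, Theorem 9.20], applied to mollifications). Taking $p<1/\gamma$ gives $u\le C_Rb(y)$ in $Q_R(y)$ for every $R$. Elliptic estimates up to the flat boundary complete the proof of (9).

The function $w_\mu=u^\mu-u$ solves $\Delta w_\mu+c_\mu w_\mu=0$ in $\{0<t<\mu\}$, with $|c_\mu|\le L$ for $\mu$ in a bounded range. It obeys the usual *narrow strip principle*: if $w_\mu\ge0$ on the boundary of a substrip $\{t_1<t<t_2\}$ of width at most $\rho_0$, then $w_\mu\ge0$ inside. Here $\rho_0^{-2}>L+n(\beta+1)^2$, and the proof is to divide by the positive strict supersolution

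$$\cos\big((t-t_1)/\rho_0\big)\prod_i\cosh((\beta+1)y_i).$$

In particular $\lambda>0$.

Suppose $\lambda=\infty$. Then $u$ is nondecreasing in $t$. No $w_\mu$ vanishes identically, since otherwise $u=0$ for $t\le2\mu$, contrary to $f(0)\ne0$. Hopf's lemma gives $u_t>0$.

From now on assume $\lambda<\infty$, and write $w=w_\lambda\ge0$. Note that $u_t\ge0$ for $0\le t\le\lambda$.

### Step 2. The periodic profile

Let $U\ge0$ be any solution in the half-space with $U(y,0)=0$ and $U^\lambda=U$ for $0\le t\le\lambda$. Then $U$ attains its minimum $0$ on $\{t=2\lambda\}$, so $\nabla U=0$ there. By symmetry, $\nabla U=0$ on $\{t=0\}$.

For each $z$, the difference $U(y+z,t)-U(y,t)$ solves a linear equation with locally bounded coefficient and has zero Cauchy data on $\{t=0\}$. It vanishes by unique continuation. Thus $U=u_0(t)$, and $u_0$ has period $2\lambda$.

If $w\equiv0$, this is the second alternative of the theorem. It remains to **exclude the case $w>0$ in $\{0<t<\lambda\}$**.

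Put $a(y)=w(y,\lambda/2)>0$. By Harnack's inequality,

$$C_{R,\rho}^{-1}\,a(y)\le w(y',t)\le C_{R,\rho}\,a(y)\qquad\text{for }|y'-y|\le R,\ \ \rho\le t\le\lambda-\rho. \tag{10}$$

By (9) and (10), $u(y,2\lambda)=w(y,0)\le C_\rho a(y)+C\rho\,b(y)$. Harnack's inequality for $1+u$ gives $b(y)\le C(1+u(y,2\lambda))$. Choosing $\rho$ small, we conclude that

$$b\le C(1+a). \tag{11}$$

We claim that

$$\inf a=0,\qquad\text{and}\qquad a(y_j)\to0\ \Longrightarrow\ u(\cdot+y_j,\cdot)\to u_0\ \text{ in }C^1_{\rm loc}(\overline{\mathbb R^N_+}). \tag{12}$$

Suppose $\inf a>0$, and fix a small $\rho>0$. By (10) and (11), $w\ge c_\rho b$ for $\rho\le t\le\lambda-\rho$. By (9), $|w_\mu-w|\le C(\mu-\lambda)b$. So $w_\mu\ge0$ in this substrip for all $\mu>\lambda$ close to $\lambda$. The narrow strip principle applies to the two remaining substrips and contradicts the definition of $\lambda$.

If $a(y_j)\to0$, the translates are precompact by (9) and (11). By (10), every limit satisfies $U^\lambda=U$, so it equals $u_0$. This proves (12).

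Consequently $u_0$ is symmetric about $\lambda$ and nondecreasing on $[0,\lambda]$. Let $\psi=u_0'$. Its zeros are simple, since otherwise $u_0$ would be constant by ODE uniqueness. Thus

$$\psi>0\text{ on }(0,\lambda),\quad \psi<0\text{ on }(\lambda,2\lambda),\quad\psi(0)=\psi(\lambda)=0,\quad\psi'(0)>0>\psi'(\lambda).$$

The function $q=f'(u_0)\in L^\infty(0,2\lambda)$ is therefore defined almost everywhere, and $\psi''+q\psi=0$.

*Linearization.* Suppose that $P_j,\tilde P_j\to u_0$ in $C^1_{\rm loc}$ of a substrip of $\{0<t<2\lambda\}$. Put $P_j^\theta=\theta P_j+(1-\theta)\tilde P_j$, and fix a locally bounded Borel representative of $f'$. Then

$$f(P_j)-f(\tilde P_j)=c_j(P_j-\tilde P_j),\qquad c_j=\int_0^1f'(P_j^\theta)\,d\theta\to q\quad\text{in }L^1_{\rm loc}. \tag{13}$$

Indeed, the $c_j$ are locally uniformly bounded, so it suffices to work on a compact box avoiding $\{t=\lambda\}$. There $|\partial_tP_j^\theta|\ge c>0$ for large $j$. A change of variable gives $\int|F(P_j^\theta)|\,dx\le C\|F\|_{L^1}$ for every Borel function $F$, and likewise for $u_0$. We may therefore approximate $f'$ in $L^1_{\rm loc}$ by continuous functions, for which the convergence is clear.

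### Step 3. The function $a$ varies slowly where it is small

**Claim.** *For every $\sigma>0$ there are $R,\delta>0$ such that*

$$a(y)<\delta,\ \ |y'-y|\le R\quad\Longrightarrow\quad a(y')\le e^{\sigma R}a(y). \tag{14}$$

The first Dirichlet eigenvalue of $-\partial_t^2-q$ on $(0,\lambda)$ is $0$, with eigenfunction $\psi$. Choose $\rho\in(0,\lambda/2)$ so that the first eigenvalue on $(\rho,\lambda-\rho)$ is less than $\sigma^2/4$. Let $\psi_\rho>0$ be the corresponding eigenfunction. Then $\Gamma=e^{-\sigma|y|/2}\psi_\rho(t)$ satisfies $\Delta\Gamma+q\Gamma\ge0$ for $|y|\ge R_0$, if $R_0$ is large.

Let $\bar w$ be any positive solution of $\Delta\bar w+q\bar w=0$ in $\{0<t<\lambda\}$ with $\bar w(0,\lambda/2)=1$. By Harnack's inequality, $\bar w\ge c\Gamma$ on $\{|y|\le R_0\}\times[\rho,\lambda-\rho]$, with $c>0$ independent of $\bar w$.

In $\{|y|>R_0\}\times(\rho,\lambda-\rho)$, the function $z=(c\Gamma-\bar w)/\psi$ satisfies $\operatorname{div}(\psi^2\nabla z)\ge0$. It is nonpositive on the boundary, and $\limsup z\le0$ at infinity. Hence $z\le0$. By translation invariance, every positive solution satisfies

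$$\bar w(y',\lambda/2)\le C_\sigma e^{\sigma|y-y'|/2}\,\bar w(y,\lambda/2)\qquad\text{for all }y,y'. \tag{15}$$

Choose $R$ with $C_\sigma<e^{\sigma R/2}$. If no $\delta$ works, then (14) fails at points $y_j$ with $a(y_j)\to0$. By (10), (12) and (13), a subsequence of $w(\cdot+y_j,\cdot)/a(y_j)$ converges locally uniformly to a solution $\bar w$ as above. It satisfies $\bar w(y',\lambda/2)\ge e^{\sigma R}$ for some $|y'|\le R$. This contradicts (15) and proves the claim.

### Step 4. A bounded solution of the linearized equation

Define the continuous function

$$M(y)=\min\Big\{1,\ \max_{0\le t\le3\lambda/2}|u(y,t)-u_0(t)|\Big\}.$$

Since $u_0(3\lambda/2)=u_0(\lambda/2)$, we have $M\ge\min\{1,a/2\}>0$.

Fix $\sigma>0$, and take $R,\delta$ as in (14), with $\delta\le\sigma$. For any $y_0$ and $y$,

$$a(y)\ge\delta\quad\Longrightarrow\quad\delta\le a(y_0)\,e^{\sigma(|y-y_0|+R)}. \tag{16}$$

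To see this, go from $y_0$ to $y$ in at most $1+|y-y_0|/R$ steps of length at most $R$. Apply (14) until the first point where $a\ge\delta$.

By (12) we can choose $y_0$ with $a(y_0)<\min\{2,\ \delta^2e^{-2\sigma R}/2\}$. Let $y_\sigma$ maximize $M(y)e^{-2\sigma|y-y_0|}$. If $a(y_\sigma)\ge\delta$, then (16) gives

$$\tfrac12a(y_0)\le M(y_0)\le e^{-2\sigma|y_\sigma-y_0|}\le\delta^{-2}e^{2\sigma R}a(y_0)^2,$$

contrary to the choice of $y_0$. Therefore

$$a(y_\sigma)<\sigma,\qquad M(y_\sigma+y)\le e^{2\sigma|y|}M(y_\sigma)\quad\text{for all }y. \tag{17}$$

Let $\sigma\to0$. By (12), $M(y_\sigma)\to0$. Put

$$v_\sigma(y,t)=\frac{u(y_\sigma+y,t)-u_0(t)}{M(y_\sigma)} .$$

For $y$ in a fixed compact set and $\sigma$ small, (17) gives $M(y_\sigma+y)<1$, and hence $|v_\sigma|\le e^{2\sigma|y|}$ for $0\le t\le3\lambda/2$. For $3\lambda/2\le t\le7\lambda/4$ we use the identity

$$(u-u_0)(y,t)=(u-u_0)(y,2\lambda-t)+w(y,2\lambda-t).$$

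Since $a\le2M$ wherever $M<1$, this identity and (10) give $|v_\sigma|\le Ce^{2\sigma|y|}$ in that range too, with $C$ independent of the compact set.

By elliptic estimates and (13), a subsequence of $v_\sigma$ converges in $C^1_{\rm loc}(\mathbb R^n\times[0,7\lambda/4))$ to a **bounded** function $v$ satisfying

$$\Delta v+q(t)v=0,\qquad v(y,0)=0,\qquad v_t(y,0)\ge0,\qquad v_t(y,\lambda)\ge0. \tag{18}$$

The two inequalities hold because $u_t\ge0$ and $u_0'=0$ at $t=0$ and at $t=\lambda$. Moreover,

$$\max_{0\le t\le3\lambda/2}|v(0,t)|=1. \tag{19}$$

### Step 5. A Liouville theorem

We show that (18) forces $v=0$ for $t\le3\lambda/2$. On that strip, elliptic estimates show that $\nabla v$ is bounded and $v$ is uniformly locally in $W^{2,2}$. Put $p=v_t(\cdot,0)\ge0$.

Let $Y(t,\xi)$ solve $Y_{tt}+qY=|\xi|^2Y$, with Cauchy data independent of $\xi$ at some $t_0\in(0,3\lambda/2]$. It depends smoothly on $\xi\in\mathbb R^n$. Given $\kappa$ with $\hat\kappa\in C_c^\infty(\mathbb R^n)$, define $\Theta$ by $\hat\Theta(\xi,t)=Y(t,\xi)\hat\kappa(\xi)$.

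The function $\Theta$ is Schwartz in $y$ and solves $\Delta\Theta+q\Theta=0$. With $*$ denoting convolution in $y$, it follows that $\Theta*v_t-\Theta_t*v$ does not depend on $t$. Thus

$$(\Theta*v_t-\Theta_t*v)(\cdot,t_0)=\Theta(\cdot,0)*p. \tag{20}$$

First take $t_0=\lambda$, with data $Y=1$, $Y_t=0$. By (18) and (20),

$$\Theta(\cdot,0)*p=\kappa*v_t(\cdot,\lambda)\ge0\qquad\text{whenever }\kappa\ge0. \tag{21}$$

The Wronskian of $Y(\cdot,0)$ and $\psi$ is constant, so

$$Y(0,0)=\psi'(\lambda)/\psi'(0)=:-\gamma_0<0 .$$

Fix a nonzero $\kappa\ge0$ with $\hat\kappa\in C_c^\infty$, and apply (21) to $\kappa(\varepsilon\,\cdot)$. After rescaling we obtain

$$\gamma_0\,\kappa*p_\varepsilon\le|r_\varepsilon|*p_\varepsilon,$$

where $p_\varepsilon(y)=p(y/\varepsilon)$ and $\hat r_\varepsilon(\xi)=\big(Y(0,\varepsilon\xi)-Y(0,0)\big)\hat\kappa(\xi)$. Note that $r_\varepsilon\to0$ in the Schwartz space as $\varepsilon\to0$.

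Integrate this inequality against $\vartheta(y)=(1+|y|)^{-n-1}$. Since $\vartheta(y)\vartheta(z)\le\vartheta(y+z)\le\vartheta(y)/\vartheta(z)$, we get

$$\Big(\gamma_0\int\kappa\vartheta-\int\frac{|r_\varepsilon|}\vartheta\Big)\int p_\varepsilon\vartheta\le0 .$$

All the integrals are finite, and the bracket is positive for small $\varepsilon$. Hence $p\equiv0$.

Now take any $t_0\in(0,3\lambda/2]$, with data $Y=0$, $Y_t=1$. Then (20) gives $\kappa*v(\cdot,t_0)=0$ whenever $\hat\kappa\in C_c^\infty$. So $v(\cdot,t_0)=0$. This contradicts (19) and proves Theorem 2. ∎

## 4. Proof of Theorem 3

Adding dummy horizontal variables, we may assume $N=3$ in (a) and $N=9$ in (b). Notation in each part is local to that part.

### (a) The growth condition is optimal

*A thin horn.* Identify $\mathbb R^2$ with $\mathbb C$. Let $r(s)$ be the inverse function of $r\mapsto\int_0^rh$. Then $\int_0^\infty r'(s)^2ds=\int_0^\infty dr/h<\infty$. For $\zeta=\xi+i\eta$ with $\xi>-1$, put

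$$G(\zeta)=3\int_0^\infty r'(s)\log\Big(1+\frac\zeta{1+s}\Big)ds,\qquad\text{so that}\qquad G'(\zeta)=3\int_0^\infty\frac{r'(s)\,ds}{1+s+\zeta}.$$

This holomorphic map has three properties.

- It is injective, because $\operatorname{Re}G'>0$ on a convex set.
- We have $|G'(\zeta)|^2\le q(\xi):=G'(\xi)^2$. The function $q$ is decreasing, and $q\in L^1(0,\infty)$ by Hilbert's inequality.
- For $\xi\ge1$ we have $\operatorname{Re}G(\zeta)\ge3\log(3/2)\int_0^\xi r'\ge r(\xi)$.

Fix $\xi_0\ge1$ with $q(\xi_0)\le1$. Let $\Pi=\{\xi>\xi_0,\ |\eta|<\pi/2\}$ and $D=G(\Pi)$. By the third property, $\overline D=G(\overline\Pi)$.

Let $A_\pm$ solve $A_\pm''=(1\pm q)A_\pm$ with $A_\pm(\xi_0)=0$ and $A_\pm'(\xi_0)=1$. Both are positive and increasing for $\xi>\xi_0$. Since $q$ is integrable, both are asymptotic to positive multiples of $e^\xi$.

Define $a_\pm(G(\zeta))=A_\pm(\xi)\cos\eta$. These functions are smooth near $\overline D$, positive in $D$ and zero on $\partial D$. In $D$ they satisfy

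$$\Delta a_+\ge a_+,\qquad\Delta a_-\le-a_-,\qquad a_+\le Ca_-,\qquad a_-\le Ce^{|y|h(|y|)} .$$

The last bound holds because $\xi=\int_0^{r(\xi)}h\le|y|h(|y|)$ at $y=G(\zeta)$.

*The epigraph.* Extend $a_-|_{\overline D}$ to a smooth function $b$ on $\mathbb R^2$. Put

$$m=|b|\mathbf 1_{\mathbb R^2\setminus D}+(\Delta b+b)^+,\qquad g=2\log\big(1+C_0(1+|y|^2)^{5/2}m\big),$$

where $C_0=\sup_{t\ge0}(1+t^2)^{5/2}e^{-t/2}$. Then $g\ge0$ is locally Lipschitz and vanishes on $\overline D$.

Let $P=(1+|x|^2)^{-1/2}$, so that $\Delta P=-3P^5$. The choice of $g$ gives $me^{-t}\le P^5$ in $\overline\Omega$. Hence

$$S=b(y)e^{-t}+P$$

is nonnegative and superharmonic in $\Omega$, and $S\le Ce^{|y|h(|y|)}$ there.

Let $\underline u=c\,a_+(y)\sin t$ in $D\times(0,\pi)$, and $\underline u=0$ elsewhere. By (K), $\underline u$ is subharmonic. It vanishes on $\partial\Omega$, and $\underline u\le S$ in $\overline\Omega$ if $c>0$ is small.

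Let $u_R$ be harmonic in $\Omega\cap B_R$ with boundary values $\underline u$. As $R\to\infty$, the $u_R$ increase to a harmonic function $u$ with $\underline u\le u\le S$. Since $g$ is locally Lipschitz and $S$ is locally bounded, local barriers show that $u$ vanishes continuously on $\partial\Omega$. The strong maximum principle gives $u>0$. Finally, $u(y,t)\le S(y,t)\to0$ as $t\to\infty$. ∎

### (b) The sign condition cannot be dropped

*A solution of the Helmholtz equation.* For $s\ge0$ put

$$P(s)=s^2-2+2\cos s,\qquad F(s)=\int_0^1(1-\theta)^2e^{is\theta}d\theta=\frac{P'(s)+iP(s)}{s^3}.$$

Integration by parts gives $sF''+(4-is)F'=iF$. The explicit formula gives

$$|F(s)|\le C(1+s)^{-1},\qquad\operatorname{Re}F(s)=\frac{2(s-\sin s)}{s^3}\ge c(1+s)^{-2}.$$

In $\mathbb R^9$ let $\alpha=|x|-t$, $\beta=|x|+t$ and $A=F(\alpha)\overline{F(\beta)}$. Away from the origin,

$$\Delta A+2iA_t=\frac2{|x|}\Big[\alpha A_{\alpha\alpha}+(4-i\alpha)A_\alpha+\beta A_{\beta\beta}+(4+i\beta)A_\beta\Big]=\frac2{|x|}[iA-iA]=0 .$$

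Hence $v=-\operatorname{Im}(e^{it}A)$ solves $\Delta v+v=0$. It is bounded, so the origin is removable and $v$ is real-analytic in $\mathbb R^9$.

The weight $m=(1+\alpha)^{-1}(1+\beta)^{-1}$ varies by a bounded factor on unit balls, and $|v|\le Cm$. Interior estimates give $|D^jv|\le C_jm$ for all $j$.

On $\{t=0\}$ we have $v=0$. With $s=|y|$ and $Q=P^2-P'^2+2PP''$,

$$v_t(y,0)=-|F(s)|^2+2\operatorname{Im}\big(F'(s)\overline{F(s)}\big)=-Q(s)/s^6<0. \tag{22}$$

The sign follows from $Q(0)=0$ and $Q'=4sP>0$ for $s>0$. The value at $y=0$ is $-1/18$.

On $\{t=2\pi j\}$, with $j\ge1$ an integer, we have $\beta-\alpha=2t\in2\pi\mathbb Z$. Therefore

$$\begin{aligned}(\alpha\beta)^3v&=P'(\alpha)P(\beta)-P(\alpha)P'(\beta)\\&=2(\beta-\alpha)\big[(\alpha-\sin\alpha)(\beta-\sin\beta)+(1-\cos\alpha)^2\big]\\&\ge t\,P'(\alpha)P'(\beta).\end{aligned}$$

Using continuity at $\alpha=0$, we obtain

$$v\ge t\operatorname{Re}F(\alpha)\operatorname{Re}F(\beta)\ge c\,m^2\qquad\text{on }\{t=2\pi j\}. \tag{23}$$

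*The counterexample.* For small $\varepsilon>0$ let

$$u=1-\cos t+\varepsilon v .$$

This function is bounded and solves $-\Delta u=u-1$.

Let $t=2\pi j+s$ with $j\ge1$ and $|s|\le\pi$, and put $m_j=m(y,2\pi j)$. By (23) and the gradient bound,

$$u\ge\frac{2s^2}{\pi^2}-C\varepsilon m_j|s|+c\,\varepsilon m_j^2>0,$$

provided $\varepsilon<8c/(\pi^2C^2)$. This condition is independent of $y$ and $j$. For small $\varepsilon$ we also have $u>0$ for $1\le t\le\pi$.

For $|t|\le1$, consider the real-analytic function

$$\frac ut=\frac{1-\cos t}t+\varepsilon\int_0^1v_t(y,\theta t)\,d\theta .$$

For small $\varepsilon$, its $t$-derivative is at least $1/4$. It is positive at $t=1$, and negative at $t=0$ by (22). So it has a unique zero $t=g(y)\in(0,1)$. By the implicit function theorem, $g$ is real-analytic and $g+|\nabla g|\le C\varepsilon$.

Thus $u$ solves (1) in $\{t>g(y)\}$. It is not monotone, since it vanishes at $t=g(y)$ while $u(y,\pi)=2+O(\varepsilon)$ and $u(y,2\pi)=O(\varepsilon)$. ∎
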